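\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\essinf}{\operatorname*{ess\,inf}}
\newcommand{\dd}{\,d}

\title{Regularity of metric surfaces via the areas of balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that the areas of small balls decide whether an infinitesimally
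Euclidean length surface carries a H\"older continuous Riemannian metric,
and determine the exponent. This also yields a criterion for bi-Lipschitz
parametrization.
\end{abstract}

\section{Introduction}
Let $M$ be a surface with a Riemannian metric of class $C^\alpha$, where
$0<\alpha<1$. On a ball of radius $r$ the metric tensor is constant up to
an error $O(r^\alpha)$, and therefore
\begin{equation}\label{eq:intro}
 \HH^2(B_r(x))=\pi r^2+O(r^{2+\alpha}).
\end{equation}
The same holds for $1<\alpha<2$, with $C^\alpha=C^{1,\alpha-1}$, because a
quadratic change of coordinates removes the first derivatives of the metric
at $x$.

For subsets of a Euclidean space, \eqref{eq:intro} in turn forces
regularity. David, Kenig and Toro \cite{DKT} proved in codimension one, and
Preiss, Tolsa and Toro \cite{PTT} in any codimension, that a closed set
satisfying \eqref{eq:intro} for extrinsic balls is a $C^{1,\beta}$ surface
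for some $\beta>0$. Their proofs use moments of the measure, and thus the
linear structure of the ambient space. In abstract metric spaces, measures
with prescribed mass on balls have been studied in dimension one
\cite{Bate}. To our knowledge, the corresponding regularity problem in
dimension two has remained open.

We solve this problem for length surfaces, without loss in the exponent.
Since normed planes satisfy \eqref{eq:intro} with no error at all, we
assume the property (ET) of Lytchak and Wenger \cite[Definition~11.1]{LWArea}.
It says that the space is infinitesimally Euclidean almost everywhere along
Sobolev discs; see Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $X$ be a length surface without boundary and let $0<\alpha<2$,
$\alpha\neq1$. The following are equivalent.
\begin{enumerate}
\item $X$ is locally isometric to planar domains with Riemannian metrics of
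class $C^\alpha$.
\item $X$ has property \textup{(ET)}, and \eqref{eq:intro} holds as
$r\to0$, locally uniformly in $x\in X$.
\end{enumerate}
In this case the metrics in \textup{(i)} can be chosen of the form
$e^{2W}|dz|^2$ with $W\in C^\alpha$.
\end{theorem}

A priori, a surface as in (ii) need not be rectifiable, let alone locally
bi-Lipschitz to the plane. Recognizing the latter property is a well-known
open problem; see \cite{HeinonenNC}. Bounds
$C^{-1}r^2\leq\HH^2(B_r(x))\leq Cr^2$ and linear local connectedness give
quasisymmetric parametrizations \cite{BK}, but not bi-Lipschitz ones
\cite{Laakso}. The classical sufficient conditions bound an integral of
curvature \cite{Toro,MS,Fu,BL}. Our second result provides a condition on
areas instead. Put
\[
 \Theta(x,r)=\frac{\HH^2(B_r(x))}{\pi r^2}.
\]

\begin{theorem}\label{thm:dini}
Let $\omega:(0,\infty)\to(0,\infty)$ be nondecreasing with
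\begin{equation}\label{eq:dini}
 \int_0^1\omega(r)\log\frac1r\,\frac{dr}r<\infty .
\end{equation}
Let $X$ be a length surface without boundary which has property
\textup{(ET)} and satisfies
\begin{equation}\label{eq:pinch}
 \Theta(x,r)=1+O(\omega(r))\qquad\text{as }r\to0,
 \text{ locally uniformly in }x.
\end{equation}
Then $X$ is locally isometric to planar domains with metrics
$e^{2W}|dz|^2$, where $W$ is continuous. In particular, for any $\eps>0$,
every point has a neighborhood which is $(1+\eps)$-bi-Lipschitz to an open
subset of the plane.
\end{theorem}

Euclidean cones show that neither the upper nor the lower bound in
\eqref{eq:pinch} suffices on its own. We do not know whether the logarithm
in \eqref{eq:dini} can be removed.

\begin{remark}\label{rem:exponents}
Proposition~\ref{prop:alpha} describes the surfaces satisfying (ii) for
every $\alpha>0$. For $\alpha=2$ they are exactly those with metrics
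$e^{2W}|dz|^2$ of locally bounded Gaussian curvature, that is, with
$\Delta W\in L^\infty_{\mathrm{loc}}$. For $\alpha>2$ they are the flat
surfaces.
\end{remark}

The closest earlier result is due to Lytchak and Stadler \cite{LS}. They
show that, under (ET), Bishop's upper bound on the areas of balls is
equivalent to a lower curvature bound. In particular, the case of vanishing
error in \eqref{eq:intro} follows from their theorem. An error of order
$r^{2+\alpha}$ with $\alpha<2$ gives no bound on curvature, not even as a
measure. We use three ingredients of \cite{LS}: the theorem itself, which
we apply to blow-ups, the conformal charts, and a monotonicity argument for
radial averages.

The proof has a qualitative and a quantitative part. We first show that a
conformal chart is close to a similarity at every point and every small
scale. We then measure how well the area measure can be approximated
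\emph{from below} by flat area elements $e^{2h}\dd z$, with $h$ harmonic,
and prove by compactness, in the manner of \cite{Caffarelli}, that the error
decays. Approximation from below is essential, since distances are
sensitive to shortcuts along sets of small measure. The upper area bound
rules out such shortcuts and makes the linearized error superharmonic. Once
shortcuts are excluded, the lower area bound makes it subharmonic.

Sections~\ref{sec:qs} and~\ref{sec:blowup} contain the qualitative part.
Section~\ref{sec:radial} bounds the conformal factor from below, and
Section~\ref{sec:harmonic} proves the decay estimate. The theorems are
deduced in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

A \emph{length surface} is a length space homeomorphic to a two-dimensional
manifold, always without boundary. We write $B_r(x)$ for open metric balls,
$D_t(z)$ for open Euclidean discs in $\CC$, and set $D_t=D_t(0)$, $\D=D_1$.
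On $\CC$ the Hausdorff measure $\HH^2$ equals Lebesgue measure $\LL^2$, and
we abbreviate $|E|=\LL^2(E)$.

A Sobolev map $u\in W^{1,2}(\D,X)$ is Lipschitz on each of countably many
compact sets which cover almost all of $\D$. At almost every point $a$ of
such a set $S$ there is a seminorm $\|\cdot\|_a$ on $\R^2$ with
\begin{equation}\label{eq:md}
 d(u(v),u(w))=\|v-w\|_a+o(|v-a|+|w-a|),\qquad v,w\in S;
\end{equation}
see \cite{Kirchheim} and \cite[Proposition~4.3]{LWArea}. The space $X$ has
\emph{property (ET)} if, for all such $u$ and almost all $a$, this seminorm
comes from a possibly degenerate inner product. Continuous Riemannian
metrics have property (ET), being locally $(1+\eps)$-bi-Lipschitz to the
plane for every $\eps>0$.

We need the following case of \cite[Theorem~1.1]{LS}.

\begin{theorem}[Lytchak--Stadler]\label{thm:LS}
A length surface with property \textup{(ET)} in which every ball of radius
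$r$ has area at most $\pi r^2$ has locally nonnegative curvature in the
sense of Alexandrov.
\end{theorem}

Let $d$ be a metric and $\mu$ a Radon measure on a domain $U\subset\CC$. We
say that $(d,\mu)$ satisfies the \emph{energy inequality} if every function
$u$ which is $1$-Lipschitz for $d$ lies in $W^{1,2}_{\mathrm{loc}}(U)$ and
\begin{equation}\label{eq:energy}
 |\nabla u|^2\,\LL^2\leq\mu .
\end{equation}
This condition is invariant under conformal changes of coordinates. A
\emph{chart} of $X$ is a topological embedding $\Phi:U\to X$ such that the
pullbacks $d$ and $\mu$ of the metric and of $\HH^2$ satisfy the energy
inequality. We identify $U$ with the open set $\Phi(U)$.

\begin{proposition}\label{prop:chart}
Let $X$ be a length surface with property \textup{(ET)} such that
$\Theta(x,r)=O(1)$ as $r\to0$, locally uniformly. For every $x\in X$ there
is a chart $\Phi:\D\to X$ with $\Phi(0)=x$.
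\end{proposition}

\begin{proof}
By \cite[Proposition~3.1]{LS}, which rests on the uniformization theorems of
\cite{Rajala,LWCanonical,MW}, there are an embedding
$\Phi\in W^{1,2}(\D,X)$ with $\Phi(0)=x$ and $f\in L^2(\D)$ such that the
seminorms \eqref{eq:md} of $\Phi$ equal $f(a)|\cdot|$ almost everywhere and
$f^2\LL^2\leq\mu$. That proposition is stated under Bishop's inequality, but
its proof only uses a bound $\HH^2(B_r)\leq Cr^2$. A $1$-Lipschitz function
$u$ satisfies $|\nabla u|\leq f$ almost everywhere, which gives
\eqref{eq:energy}.
\end{proof}

A metric $d$ on $U$ is \emph{$\eta$-quasisymmetric}, for a homeomorphism
$\eta$ of $[0,\infty)$, if
$d(x,z)\leq\eta(|z-x|/|y-x|)\,d(x,y)$ for all distinct $x,y,z\in U$. We
refer to \cite{Heinonen,AIM} for quasisymmetric and quasiconformal maps.

In Sections~\ref{sec:qs}--\ref{sec:harmonic}, $X$ denotes a length surface
with property (ET) which satisfies \eqref{eq:pinch} for a positive
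nondecreasing function $\omega$ with $\int_0^1\omega(r)\dd r/r<\infty$.

\section{Conformal charts: quasisymmetry}\label{sec:qs}

The two-sided area bound prevents small balls from cutting off long fingers.
Given this, the next statement follows from a standard capacity estimate;
compare \cite{HK,BK}.

\begin{proposition}\label{prop:qs}
For every chart $\Phi:\D\to X$, the metric $d$ is quasisymmetric on a disc
around $0$.
\end{proposition}

\begin{proof}
After restricting and rescaling the chart, we may assume that
$\frac9{10}\leq\Theta(x,r)\leq\frac{11}{10}$ whenever $x\in\D$ and $r$ is at
most ten times the $d$-diameter of $\D$. Choose $\rho<1/8$ such that the
$d$-diameter $\delta$ of $D_\rho$ satisfies $B_{4\delta}(0)\subset D_{1/4}$.
Let $x,y,z\in D_\rho$ with $0<|z-x|\leq|y-x|$, and put
\[
 a=2\,d(x,y),\qquad b=d(x,z)/10 .
\]

We claim that the component $V$ of $\{d(x,\cdot)>b\}\subset X$ containing
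$z$ meets the circle $\partial D_{1/2}$. If not, then $V\subset D_{1/2}$,
and $d(x,\cdot)$ attains its maximum $t\geq10b$ over $\overline V$ at a
point $p\in V$. Any curve from $p$ to a point $q\notin V$ meets
$\{d(x,\cdot)\leq b\}$, so $d(p,q)\geq t+d(x,q)-2b$. It follows that
\[
 B_{2t}(p)\subset B_{t+2b}(x)\subset B_{6t/5}(x),
\]
which is incompatible with the bounds on $\Theta$.

Thus there is a path $F$ from $z$ to $\partial D_{1/2}$ outside $B_b(x)$.
There is also a path $E$ from $x$ to $y$ inside $B_a(x)$. Both have
Euclidean diameter at least $|y-x|$, and their Euclidean distance is at most
$|y-x|$. Suppose that $b\geq2a$. The function
\[
 u=\min\Bigl\{1,\max\Bigl\{0,\frac{\log(b/d(x,\cdot))}{\log(b/a)}\Bigr\}\Bigr\}
\]
has compact support in $\D$, equals $1$ on $E$ and vanishes on $F$. By the
Loewner property of the plane \cite[Chapter~8]{Heinonen}, its Dirichlet
energy is at least an absolute constant $c>0$. On the other hand,
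\eqref{eq:energy} and a decomposition into dyadic annuli give
\[
 \int|\nabla u|^2\leq\frac1{\log^2(b/a)}
 \int_{B_b(x)\setminus B_a(x)}\frac{d\mu}{d(x,\cdot)^2}
 \leq\frac C{\log(b/a)} .
\]
Hence $d(x,z)\leq C'd(x,y)$ with an absolute constant $C'$. So the identity
from $D_\rho$ to $(D_\rho,d)$ is weakly quasisymmetric. The target is
doubling by the area bounds, and \cite[Theorem~10.19]{Heinonen} shows that
the map is quasisymmetric.
\end{proof}

From now on we fix a chart $\Phi:\D\to X$ with relatively compact image in
which $d$ is $\eta$-quasisymmetric. Multiplying $\omega$ by a constant, we
assume that $|\Theta(x,r)-1|\leq\omega(r)$ for all $x\in\D$ and all small
$r$. We set $K=\overline D_{1/2}$.

\section{Conformal charts: blow-ups}\label{sec:blowup}

For $z\in K$ and $0<t<1/2$ define $\lambda(z,t)>0$ by
$\mu(D_t(z))=\pi\lambda(z,t)^2$, and consider the rescalings
\[
 d_{z,t}(v,w)=\frac{d(z+tv,z+tw)}{\lambda(z,t)},\qquad
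 \mu_{z,t}(E)=\frac{\mu(z+tE)}{\lambda(z,t)^2}.
\]
The aim of this section is the following result.

\begin{proposition}\label{prop:blowup}
As $t\to0$, the metrics $d_{z,t}$ converge locally uniformly to the
Euclidean metric and the measures $\mu_{z,t}$ converge weakly to $\LL^2$.
The convergence is uniform in $z\in K$.
\end{proposition}

Call a pair $Y=(d_Y,m)$, consisting of a metric and a Radon measure on
$\CC$, a \emph{uniform plane} if
\begin{enumerate}
\item $d_Y$ is geodesic and $\eta$-quasisymmetric;
\item every ball of radius $r$ has measure $\pi r^2$;
\item $(d_Y,m)$ satisfies the energy inequality.
\end{enumerate}
By (i), the metric $d_Y$ is proper and induces the usual topology.

\begin{lemma}\label{lem:limits}
If $z_k\in K$ and $t_k\to0$, then a subsequence of
$(d_k,\mu_k)=(d_{z_k,t_k},\mu_{z_k,t_k})$ converges to a uniform plane. The
same holds for rescalings of a uniform plane.
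\end{lemma}

\begin{proof}
Balls are connected. Hence, by quasisymmetry, a small disc $D_t(z)$ lies
between two balls centered at $z$ with radii comparable to $d(z,z+t)$. Thus
$\lambda(z,t)$ is comparable to $d(z,z+t)$. By the Arzel\`a--Ascoli theorem,
a subsequence of $d_k$ converges locally uniformly to an
$\eta$-quasisymmetric metric $d_Y$ on $\CC$. We may assume that $\mu_k\to m$
weakly. For each $R$, the $d_k$-balls of radius $R$ about $0$ stay in a
bounded subset of $\CC$. So approximate midpoints and the areas of balls
pass to the limit, and (i) and (ii) follow.

Let $u$ be $1$-Lipschitz for $d_Y$. The functions
$u_k=\min_{|w|\leq R}(u(w)+d_k(w,\cdot))$ are $1$-Lipschitz for $d_k$ and
converge to $u$ uniformly on $D_R$. Lower semicontinuity of the Dirichlet
integral gives $u\in W^{1,2}(D_R)$ and
$\int\chi|\nabla u|^2\leq\int\chi\dd m$ for all nonnegative
$\chi\in C_c(D_R)$. This proves (iii). The argument for rescalings of a
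uniform plane is identical.
\end{proof}

Property (ET) is not preserved under general Gromov--Hausdorff limits. Here
it survives because the energy inequality does.

\begin{lemma}\label{lem:normed}
If a uniform plane is isometric to a normed plane, then $d_Y$ is a constant
multiple of the Euclidean metric of $\CC$.
\end{lemma}

\begin{proof}
Let $\Psi:(\CC,d_Y)\to(\R^2,\|\cdot\|)$ be an isometry, and let $B$ be the
closed unit ball of the norm. As a self-map of the Euclidean plane, $\Psi$
is quasisymmetric, hence quasiconformal. By (ii) and differentiation of
measures, $\Psi_*m=\pi|B|^{-1}\LL^2$. Therefore $m=J\LL^2$, where
$J=\pi|B|^{-1}|\det D\Psi|$ is positive almost everywhere.

Apply (iii) to $\xi\circ\Psi$ for a countable dense set of linear forms
$\xi$ of dual norm one. We obtain
\[
 D\Psi(z)(\overline\D)\subset\sqrt{J(z)}\,B
 \qquad\text{for almost every }z.
\]
These two convex bodies have the same area, so they coincide. Thus $B$ is an
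ellipse, and $\Psi$ is $1$-quasiconformal for the corresponding inner
product. A $1$-quasiconformal homeomorphism between Euclidean planes is a
similarity.
\end{proof}

\begin{lemma}\label{lem:ET}
Every uniform plane has property \textup{(ET)}.
\end{lemma}

\begin{proof}
Degenerate seminorms on $\R^2$ come from degenerate inner products. So if
(ET) fails, there is a map $u:S\to Y$ satisfying \eqref{eq:md} at a density
point $a$ of $S$, with a non-Euclidean norm $\|\cdot\|_a$. Rescaling $Y$ at
$u(a)$ and using Lemma~\ref{lem:limits}, we obtain an isometric embedding of
$(\R^2,\|\cdot\|_a)$ into a uniform plane. The image is closed by
completeness and open by invariance of domain. Hence the embedding is onto,
contrary to Lemma~\ref{lem:normed}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:blowup}]
Let $Y$ be a limit of a sequence $(d_{z_k,t_k},\mu_{z_k,t_k})$ as in
Lemma~\ref{lem:limits}. Since $m$ has density one everywhere,
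$\HH^2_Y\leq m\leq4\HH^2_Y$ by \cite[Theorem~2.4.3]{AT}. By
Lemma~\ref{lem:ET} and Theorem~\ref{thm:LS}, $Y$ is a complete Alexandrov
surface of nonnegative curvature. On such a surface $\HH^2_Y$ has density
one almost everywhere, so differentiation gives $m=\HH^2_Y$. Thus equality
holds in Bishop's inequality for all radii, and $Y$ is isometric to the
Euclidean plane \cite[Theorem~10.2]{BGP}. By Lemma~\ref{lem:normed},
$d_Y(v,w)=c|v-w|$ and $m=c^2\LL^2$. Finally, $c=1$ because
$\mu_{z,t}(\D)=\pi$.
\end{proof}

In particular, uniformly in $z\in K$,
\begin{equation}\label{eq:dist}
 d(z,w)=(1+o(1))\,\lambda(z,|w-z|)\qquad\text{as }w\to z .
\end{equation}
The results of this section hold equally for any other compact set
$K\subset\D$. Applying \eqref{eq:dist} to fine partitions of a curve, we can
convert lower bounds for area into lower bounds for the length of
\emph{every} curve.

\begin{lemma}\label{lem:length}
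Let $U\subset\D$ be open, and let $g>0$ be continuous with
$\mu\geq g^2\LL^2$ on $U$. Then every curve $\gamma$ in $U$ has $d$-length
at least $\int_\gamma g\,|dz|$.
\end{lemma}

This statement is invariant under conformal changes of coordinates.

\section{The radial inequality}\label{sec:radial}

The next lemma is a variant of \cite[Lemma~5.4]{LS} and relies on the same
square inequality. We apply it to the symmetric rearrangement of the
distance function, rather than along individual rays. The lemma holds in our
chart and in any conformal reparametrization of a part of it. We denote by
$f^2$ the density of the absolutely continuous part of $\mu$ in the
coordinates at hand.

Let $r$ be small and let $B_r(x)$ be relatively compact in the coordinate
domain. For $0<s\leq r$ put
\begin{equation}\label{eq:H}
 \ell_x(s)=\frac12\log\frac{\pi s^2}{|B_s(x)|},\qquad
 H_x(s)=\frac2{s^2}\int_0^sq\,\ell_x(q)\dd q .
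\end{equation}
Since balls are nested,
\begin{equation}\label{eq:nested}
 \ell_x(s)\geq\ell_x(r)+\log(s/r).
\end{equation}

\begin{lemma}\label{lem:radial}
For almost every $x$ and all $r$ as above,
\[
 \log f(x)\geq H_x(r)-\int_0^r\omega(s)\frac{ds}s .
\]
\end{lemma}

\begin{proof}
Let $x$ be a point at which $\mu(D_t(x))/\pi t^2\to f(x)^2<\infty$. We drop
the index $x$ and define $\varrho(s)$ by $\pi\varrho(s)^2=|B_s(x)|$. By
Proposition~\ref{prop:blowup}, $\ell(s)\to\log f(x)\in[-\infty,\infty)$ as
$s\to0$. Together with \eqref{eq:nested}, this shows that $H$ is finite and
locally Lipschitz on $(0,r]$, and that $H(s)\to\log f(x)$.

Fix $s<r$. The symmetric decreasing rearrangement of $(s-d(x,\cdot))_+$ is
$(s-Q(|\cdot|))_+$, where $Q$ is the generalized inverse of $\varrho$. By
the P\'olya--Szeg\H o inequality \cite[Lemma~7.17]{LL} and
\eqref{eq:energy}, the function $Q$ is locally absolutely continuous on
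$(0,\varrho(s)]$, increases from $0$ to $s$, and satisfies
\[
 \int_0^{\varrho(s)}t\,Q'(t)^2\dd t
 \leq\frac{\mu(B_s(x))}{2\pi}=\frac{s^2}2\,\Theta(x,s).
\]
Fubini's theorem and the identity $\ell(q)=\log(q/\varrho(q))$ give
\[
 \int_0^{\varrho(s)}Q(t)^2\frac{dt}t
 =\int_0^s2q\log\frac{\varrho(s)}{\varrho(q)}\dd q
 =s^2\Bigl(\frac12+H(s)-\ell(s)\Bigr).
\]
As $tQ'^2+Q^2/t\geq2QQ'$, the two left-hand sides add up to at least $s^2$.
Hence, for almost every $s$,
\[
 sH'(s)=2\bigl(\ell(s)-H(s)\bigr)\leq\Theta(x,s)-1\leq\omega(s).
\]
Integration over $(0,r)$ completes the proof.
\end{proof}

\section{Harmonic approximation}\label{sec:harmonic}

\subsection{The excess}
Let $z\in K$ and $0<t<1/2$. A harmonic function $h$ on $D_t(z)$ is
\emph{admissible} if $\mu\geq e^{2h}\LL^2$ on $D_t(z)$. Its \emph{excess} is
the number
\[
 \frac1{\lambda(z,t)^2}\Bigl(\mu(D_t(z))-\int_{D_t(z)}e^{2h}\Bigr).
\]
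Let $E(z,t)$ be the infimum of the excess over all admissible functions. We
also set
\[
 L(z,t)=\log\frac{\lambda(z,t)}t,\qquad
 \Omega(r)=\omega(r)+\int_0^r\omega(s)\frac{ds}s .
\]

\begin{lemma}\label{lem:small}
As $t\to0$, we have $E(z,t)\to0$ uniformly in $z\in K$.
\end{lemma}

\begin{proof}
Put $r=\lambda(z,t)$. For each fixed $\sigma\in(0,1]$,
Proposition~\ref{prop:blowup} gives $\ell_x(\sigma r)-L(z,t)\to0$, uniformly
in $z\in K$ and $x\in D_t(z)$. By \eqref{eq:nested} and Fatou's lemma,
$H_x(r)\geq L(z,t)-o(1)$. Lemma~\ref{lem:radial} now shows that a constant
function $L(z,t)-o(1)$ is admissible. Its excess is $o(1)$.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $z_k\in K$ and $t_k\to0$, and let $h_k$ be admissible on $D_{t_k}(z_k)$
with excess tending to zero. Then $h_k(z_k+t_k\,\cdot)-L(z_k,t_k)\to0$
locally uniformly on $\D$.
\end{lemma}

\begin{proof}
These functions have the form $\log|g_k|$ with $g_k$ holomorphic. By
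Proposition~\ref{prop:blowup}, $|g_k|^2\LL^2\to\LL^2$ weakly on $\D$. So the
$g_k$ form a normal family, and each limit has modulus one.
\end{proof}

\subsection{Decay of the excess}
The following estimate is the core of the proof. The factor $\theta$ can be
taken arbitrarily small because the solutions of the linearized problem turn
out to be harmonic, and so can be absorbed entirely into $h$. This is why no
exponent is lost in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:decay}
For every $\theta>0$ there are $t_*,C>0$ such that, for all $z\in K$ and
$0<t\leq t_*$,
\[
 E(z,t/10)\leq\theta\,E(z,t)+C\,\Omega(\lambda(z,t)).
\]
\end{proposition}

Suppose that the proposition fails for some $\theta$. Then there are
$z_k\in K$ and $t_k\to0$ such that the numbers $\eps_k=E(z_k,t_k/10)$
satisfy
\begin{equation}\label{eq:contra}
 E(z_k,t_k)<\eps_k/\theta,\qquad \Omega(\lambda(z_k,t_k))<\eps_k/k .
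\end{equation}
By Lemma~\ref{lem:small}, $\eps_k\to0$. We pass to the rescaled metrics and
measures of Section~\ref{sec:blowup} and choose admissible functions $h_k$
on $\D$ with excess less than $\eps_k/\theta$. Let $G_k$ be holomorphic with
$|G_k'|=e^{h_k}$, $G_k(0)=0$ and $G_k'(0)>0$. By Lemma~\ref{lem:normal},
$G_k$ converges to the identity locally uniformly. For large $k$ we may
therefore use $G_k$ as a new coordinate, ranging over $U=D_{9/10}$.

Let $d_k$ and $\mu_k$ be the rescaled metric and measure in this coordinate,
and let $B^k_s(x)$ denote the balls of $d_k$. Then $d_k$ converges uniformly
on $U$ to the Euclidean metric, and
\begin{equation}\label{eq:nu}
 \mu_k=\LL^2+2\eps_k\nu_k,\qquad \nu_k\geq0,\qquad
 \nu_k(U)\leq\frac1{2\theta}.
\end{equation}
For large $k$, the balls $B^k_s(x)$ with $x\in D_{1/2}$ and $s\leq1/4$ lie
in $D_{4/5}$, since they are connected. By \eqref{eq:contra}, they satisfy
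\begin{equation}\label{eq:balls}
 \mu_k(B^k_s(x))=\pi s^2(1+o(\eps_k)),
\end{equation}
and the error term in Lemma~\ref{lem:radial} is $o(\eps_k)$ as well,
uniformly in $x$ and $s$.

Passing to a subsequence, we assume that $\nu_k\to\nu$ weakly on $U$. Let
$w_k$ be the density of the absolutely continuous part of $\nu_k$. Besides
the weak limit, which controls areas, we need the lower relaxed limit in the
sense of Barles and Perthame \cite{BP}, which controls distances:
\[
 w(x)=\lim_{\delta\downarrow0}\,\liminf_{k\to\infty}\,
 \essinf_{D_\delta(x)}w_k\in[0,\infty].
\]
The function $w$ is lower semicontinuous. A finite covering argument shows
that, for a continuous function $\varphi$ and a compact set $A\subset U$,
\begin{equation}\label{eq:relaxed}
 \varphi<w\text{ on }A\quad\Longrightarrow\quad
 \varphi\leq w_k\text{ a.e.\ on }A\text{ for all large }k.
\end{equation}
Approximating $w$ from below, we deduce that $\nu\geq w\LL^2$.

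\begin{lemma}[The upper area bound]\label{lem:super}
On $D_{1/2}$ we have $\nu=w\LL^2$, and $\Delta w\leq0$ in the sense of
distributions. Moreover, for every $x\in D_{1/2}$ and $0<r\leq1/4$,
\begin{equation}\label{eq:mean}
 w(x)\geq(\kappa_r*\nu)(x),\qquad\text{where }
 \kappa_r(y)=\frac2{\pi r^2}\log_+\frac r{|y|}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the functions \eqref{eq:H} for the metric $d_k$. From
$-\log a\geq1-a$, \eqref{eq:nu} and \eqref{eq:balls} we get
\[
 \ell_x(s)\geq\frac12\Bigl(1-\frac{|B^k_s(x)|}{\pi s^2}\Bigr)
 \geq\eps_k\frac{\nu_k(B^k_s(x))}{\pi s^2}-o(\eps_k).
\]
Since $\frac12\log(1+2\eps_kw_k)\leq\eps_kw_k$, Lemma~\ref{lem:radial} and
Fubini's theorem yield, for almost every $x\in D_{1/2}$,
\begin{equation}\label{eq:wk}
\begin{aligned}
 w_k(x)&\geq\frac2{\pi r^2}\int_0^r\nu_k(B_s^k(x))\frac{ds}s-o(1)\\
 &=\frac2{\pi r^2}\int\log_+\frac r{d_k(x,y)}\dd\nu_k(y)-o(1).
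\end{aligned}
\end{equation}
Now let $x\in D_{1/2}$ be arbitrary and let $c>w(x)$. Along a subsequence
there are points $x_k\to x$ at which \eqref{eq:wk} holds and $w_k(x_k)<c$.
If we truncate the integrands in \eqref{eq:wk} at a fixed height, they
converge uniformly and have support in $\overline D_{4/5}$. Letting first
$k$ and then the height tend to infinity, we obtain
$c\geq(\kappa_r*\nu)(x)$. This proves \eqref{eq:mean}.

The kernel $\kappa_r$ is radial, has integral one and is supported in
$\overline D_r$. Letting $r\to0$ in \eqref{eq:mean} gives $w\LL^2\geq\nu$,
hence equality, on $D_{1/2}$. For a test function $\chi$, the functions
$r^{-2}(\kappa_r*\chi-\chi)$ converge uniformly to $\Delta\chi/16$. Testing
\eqref{eq:mean} with $\chi\geq0$ thus gives $\Delta w\leq0$.
\end{proof}

The next proof contains a one-sided form of the first variation of the area
of a ball. For $C^1$ perturbations of the Euclidean metric, see
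\cite[Lemma~2.1]{WW}.

\begin{lemma}[The lower area bound]\label{lem:sub}
On $D_{1/4}$ we have $\Delta w\geq0$ in the sense of distributions.
\end{lemma}

\begin{proof}
Fix $x\in D_{1/4}$, a radius $r<1/8$, and a smooth function $\varphi$ with
$\varphi<w$ on $\overline D_{2/5}$. For large $k$ we have
$B^k_r(x)\subset D_{2/5}$, and $\mu_k\geq(1+2\eps_k\varphi)\LL^2$ on
$D_{2/5}$ by \eqref{eq:relaxed}. By Lemma~\ref{lem:length}, every curve
$\gamma$ in $D_{2/5}$ has $d_k$-length at least
$\int_\gamma(1+2\eps_k\varphi)^{1/2}|dz|$.

The function
\[
 \psi(y)=|y-x|\int_0^1\varphi(x+s(y-x))\dd s
\]
is Lipschitz on $D_{2/5}$ and smooth away from $x$, with radial derivative
$\varphi$. Hence $u_k(y)=|y-x|+\eps_k\psi(y)$ satisfies
\[
 |\nabla u_k|^2=1+2\eps_k\varphi+O(\eps_k^2).
\]
Each point of $B^k_r(x)$ is joined to $x$ within this ball by a curve of
$d_k$-length less than $r$. Consequently $u_k\leq r+O(\eps_k^2)$ on
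$B^k_r(x)$. Along rays from $x$ the derivative of $u_k$ is $1+O(\eps_k)$, so
\[
 B^k_r(x)\subset\bigl\{x+te^{i\vartheta}:\
 0\leq t\leq r-\eps_k\psi(x+re^{i\vartheta})+O(\eps_k^2)\bigr\}.
\]
Integrating in polar coordinates and using \eqref{eq:nu} and
\eqref{eq:balls}, we find
\[
 \pi r^2-o(\eps_k)\leq\mu_k(B^k_r(x))
 \leq\pi r^2-\eps_k\int_{D_r(x)}\frac{r\,\varphi(y)}{|y-x|}\dd y
 +2\eps_k\nu_k(B^k_r(x))+O(\eps_k^2).
\]
Moreover,
$\limsup_k\nu_k(B^k_r(x))\leq\nu(\overline D_r(x))=\int_{D_r(x)}w$ by
Lemma~\ref{lem:super}. We divide by $\eps_k$, let $k\to\infty$, and then let
$\varphi$ increase to $w$. The result is
\[
 (\sigma_r*w)(x)\geq0,\qquad\text{where }
 \sigma_r(y)=\Bigl(2-\frac r{|y|}\Bigr)\mathbf 1_{D_r}(y).
\]
The radial kernel $\sigma_r$ satisfies $\int\sigma_r=0$ and
$\int|y|^2\sigma_r=\pi r^4/3$. Thus $r^{-4}\sigma_r*\chi$ converges
uniformly to $\frac\pi{12}\Delta\chi$ for every test function $\chi$, and
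the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
By Lemmas~\ref{lem:super} and~\ref{lem:sub}, $w$ agrees almost everywhere on
$D_{1/4}$ with a harmonic function $v$. By \eqref{eq:mean} and the mean
value property, $w\geq v$ at every point of $D_{1/4}$. Put $\delta=1/200$.
For large $k$, \eqref{eq:relaxed} gives
\[
 \mu_k\geq\bigl(1+2\eps_k(v-\delta)\bigr)\LL^2
 \geq e^{2\eps_k(v-2\delta)}\LL^2\qquad\text{on }D_{1/5}.
\]
Since $\nu_k(D_{1/5})\to\int_{D_{1/5}}v$ and $4|D_{1/5}|<1$, we also have,
for large $k$,
\[
 \mu_k(D_{1/5})-\int_{D_{1/5}}e^{2\eps_k(v-2\delta)}
 \leq2\eps_k\Bigl(\nu_k(D_{1/5})-\int_{D_{1/5}}(v-2\delta)\Bigr)
 \leq\delta\eps_k .
\]
We now undo the change of coordinates. As $G_k(D_{1/10})\subset D_{1/5}$,
the harmonic function $h_k+\eps_k(v\circ G_k-2\delta)$ is admissible on
$D_{1/10}$. By Proposition~\ref{prop:blowup},
$\lambda(z_k,t_k/10)/\lambda(z_k,t_k)\to1/10$. Hence
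\[
 \eps_k=E(z_k,t_k/10)\leq(100+o(1))\,\delta\eps_k
 =\bigl(\tfrac12+o(1)\bigr)\eps_k ,
\]
a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:dini}]
We work in a chart around the given point, chosen as at the end of
Section~\ref{sec:qs}. Fix $\theta\in(0,1)$ and put
\[
 t_j=10^{-j},\qquad r_j=\sup_{z\in K}\lambda(z,t_j),\qquad
 E_j=\theta^j+\sup_{z\in K}E(z,t_j).
\]
Below, $j$ is large, and the constants do not depend on $j$ or on points of
$K$. Proposition~\ref{prop:decay} gives
\begin{equation}\label{eq:iterate}
 E_{j+1}\leq\theta E_j+C\,\Omega(r_j).
\end{equation}
By Proposition~\ref{prop:blowup}, $r_{j+1}\leq r_j/5$. Condition
\eqref{eq:dini} implies that $\int_0^1\Omega(r)\dd r/r<\infty$, so
$\sum\Omega(r_j)<\infty$. By \eqref{eq:iterate}, the tails
$T_j=\sum_{i\geq j}E_i$ are finite and tend to zero.

For $z\in K$ choose an admissible function $h_{z,j}$ on $D_{t_j}(z)$ with
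excess at most $E_j$. Let $z,y\in K$ with $|y-z|\leq t_j/2$, and put
$D=D_{t_{j+1}/2}(y)$. By Lemma~\ref{lem:normal} and
Proposition~\ref{prop:blowup}, both $h_{z,j}$ and $h_{y,j+1}$ differ from
$L(z,t_j)$ by at most $1$ on $D$. Comparing each of the two area elements
with $\mu$, we get
\[
 \int_D\bigl|e^{2h_{z,j}}-e^{2h_{y,j+1}}\bigr|
 \leq C(E_j+E_{j+1})\,\lambda(z,t_j)^2 .
\]
So the average of $|h_{z,j}-h_{y,j+1}|$ over $D$ is at most
$C(E_j+E_{j+1})$. By the mean value property,
\begin{equation}\label{eq:step}
 |h_{z,j}(y)-h_{y,j+1}(y)|\leq C(E_j+E_{j+1}).
\end{equation}
Taking $z=y$, we see that $W(y)=\lim_jh_{y,j}(y)$ exists. Summing
\eqref{eq:step} yields
\begin{equation}\label{eq:approx}
 |W-h_{z,j}|\leq CT_j\qquad\text{on }K\cap D_{t_j/2}(z).
\end{equation}
In particular, $W$ is continuous on $K$. By Lemma~\ref{lem:normal} and
Proposition~\ref{prop:blowup}, $L(z,t)\to W(z)$ uniformly on $K$ as $t\to0$.
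Thus \eqref{eq:dist} becomes
\[
 d(z,y)=(1+o(1))\,e^{W(z)}|y-z|\qquad\text{as }y\to z,
\]
uniformly in $z\in K$. Therefore $d$ and $e^{2W}|dz|^2$ assign the same
length to every curve in $D_{1/2}$. Since $X$ is a length space, the chart
is a local isometry.
\end{proof}

Let $\alpha>0$. We say that a continuous function $W$ on a planar domain is
\emph{harmonic to order $\alpha$} if, for every $z$ and all small $t$, it
differs on $D_t(z)$ from some harmonic function by $O(t^\alpha)$, locally
uniformly in $z$.

\begin{proposition}\label{prop:alpha}
Let $\alpha>0$. A length surface has property \textup{(ET)} and satisfies
\eqref{eq:intro} locally uniformly if and only if it is locally isometric to
planar domains with metrics $e^{2W}|dz|^2$, where $W$ is harmonic to order
$\alpha$.
\end{proposition}

\begin{proof}
Assume (ET) and \eqref{eq:intro}. We follow the preceding proof with
$\omega(r)=Cr^\alpha$ and $\theta=\frac12\,10^{-\alpha}$. Since $W$ is
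bounded on $K$, we have $r_j\leq Ct_j$. So \eqref{eq:iterate} gives
$E_j\leq Ct_j^\alpha$ and $T_j\leq Ct_j^\alpha$, and the claim follows from
\eqref{eq:approx}.

Conversely, let $h$ be harmonic with $|W-h|=O(t^\alpha)$ on $D_t(z)$, and
let $G$ be holomorphic with $|G'|=e^h$. As $t\to0$, the function $h-W(z)$
tends to zero uniformly on $D_t(z)$. So, for small $t$, the map $G$ embeds
$D_{t/2}(z)$, and the image contains the disc of radius $e^{W(z)}t/3$ about
$G(z)$. As a map from $e^{2W}|dz|^2$ to the Euclidean metric, $G$ changes
lengths and areas by factors $1+O(t^\alpha)$. This gives \eqref{eq:intro}
for $r=e^{W(z)}t/4$. Property (ET) holds since $W$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (i). Property (ET) holds by continuity of the metric. After a linear
change of coordinates, followed by a quadratic one if $\alpha>1$, the metric
tensor near a given point is $\delta_{ij}+O(|z|^\alpha)$, with locally
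uniform constants. This implies \eqref{eq:intro}.

Assume (ii), and let $W$ be as in Proposition~\ref{prop:alpha}. Let $h_t$ be
harmonic with $|W-h_t|\leq Ct^\alpha$ on $D_t(z)$. Interior estimates give
$|\nabla^2(h_t-h_{t/2})|\leq Ct^{\alpha-2}$ on $D_{t/4}(z)$. Since
$\alpha<2$, summation over dyadic scales shows that
$|\nabla^2h_t|\leq Ct^{\alpha-2}$ on $D_{t/2}(z)$. Taking $t=4|y|$, we
obtain
\[
 |W(z+y)+W(z-y)-2W(z)|\leq C|y|^\alpha
\]
for small $y$, locally uniformly in $z$. For a continuous function and
$\alpha\in(0,2)\setminus\{1\}$, this estimate characterizes the class
$C^\alpha$; see \cite[Chapter~V, Section~4]{Stein}.
\end{proof}

It remains to justify Remark~\ref{rem:exponents}. If $W$ is harmonic to
order $\alpha$, its average over $D_t(z)$ equals $W(z)+O(t^\alpha)$.
Dividing the difference by $t^2$ and passing to the limit in distributions,
we find that $\Delta W$ is locally bounded if $\alpha=2$ and vanishes if
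$\alpha>2$. Conversely, suppose that $W$ is continuous and
$|\Delta W|\leq C$. By the maximum principle, $W$ differs on $D_t(z)$ by at
most $Ct^2/4$ from the harmonic function with the same boundary values.

\end{document}
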